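\documentclass[11pt,a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\epsilon}

\title{Local Algorithms for Densely Connected Clusters\\ Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a graph contains a pair of clusters with bipartiteness ratio $\beta$ and volume $\gamma$. Starting from one vertex of the pair, known local algorithms guarantee a ratio no better than $\sqrt\beta$. We show that this loss is avoidable. For every $\theta\in[1/2,1]$ we give a local algorithm that finds a pair of ratio $\beta^{\theta}\,\mathrm{polylog}\,\gamma$ and volume $O(\gamma)$ in time $\gamma^{1+(2\theta-1)^2+o(1)}\beta^{-\theta}$. For $\theta=1$ this is a polylogarithmic approximation, and the time is $\gamma^{2+o(1)}$. The same bounds hold for the flow ratio in digraphs, where the previous exponent was $1/3$. For conductance we obtain a deterministic constant-factor approximation with output volume and running time $O(\gamma^{2+\eps})$. The key step is an approximate symmetry of the $q$-Laplacian, which lets us analyse a nonlinear diffusion started at a single vertex.
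\end{abstract}

\section{Introduction}

A local clustering algorithm receives one vertex of a large graph and must find a good cluster after reading only a small part of the graph. Quality is usually measured by conductance. Li and Peng~\cite{LP13} and Macgregor and Sun~\cite{MS21} studied the version in which the target is a pair of sets $L,R$, with most of their edges running between them, and quality is measured by the bipartiteness ratio. For both objectives, the known guarantees that need no further assumption lose a square root: a target of value $\beta$ leads to an output of value $\sqrt\beta$ or worse. This loss is often called the Cheeger barrier.

\subsection{Our Contribution}

We give local algorithms that pass this barrier from a single seed, with no assumption on the internal structure of the target. To our knowledge they are the first to do so.

Our first result, Theorem~\ref{thm:main}, concerns undirected graphs. It provides a trade-off between the exponent of $\beta$ in the output ratio and the exponent of the target volume $\gamma$ in the running time (Table~\ref{tab}). Raising the former by $\delta$ raises the latter by only $4\delta^2$. At one end we recover the guarantee of Li and Peng. At the other we obtain ratio $O(\beta\log\gamma)$, which is the approximation factor of the global algorithm of Soma, Ye and Yoshida~\cite{SYY25} with $\gamma$ in place of the size of the graph.

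\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Algorithm & Ratio & Volume & Time\\
\midrule
Li and Peng~\cite{LP13} & $\sqrt{\beta}$ & $\gamma^{1+\eps}$ & $\gamma^{1+\eps}\beta^{-2}$\\
Theorem~\ref{thm:main}, $\theta=1/2$ & $\sqrt{\beta\log\gamma}$ & $\gamma$ & $\gamma\beta^{-1/2}$\\
Theorem~\ref{thm:main}, $\theta=1/2+\delta$ & $\min\{\sqrt\beta,\ \beta^{1/2+\delta}\log\gamma\}$ & $\gamma^{1+4\delta^2+\eps}$ & $\gamma^{1+4\delta^2+\eps}\beta^{-1/2-\delta}$\\
Theorem~\ref{thm:main}, $\theta=1$ & $\min\{\sqrt\beta,\ \beta\log\gamma\}$ & $\gamma(\beta\gamma)^{1+\eps}$ & $\gamma^{2+\eps}$\\
\bottomrule
\end{tabular}
\caption{\small Guarantees up to constant factors, for an arbitrary constant $\eps>0$. Running times omit factors $\gamma^{o(1)}$. In the last two rows the volume can be reduced to $4\gamma$, with ratio $O(\beta^\theta\log^3\gamma)$.\label{tab}}
\end{table}

For conductance the same trade-off holds without logarithmic factors in the approximation (Theorem~\ref{thm:cond}). In particular, from one vertex of a set of conductance $\phi$ and volume $\gamma$, we deterministically find a set of conductance $O(\phi/\eps)$ and volume $O(\gamma^{2+\eps})$.

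Our second result, Theorem~\ref{thm:dir}, concerns digraphs. For a target of flow ratio $\phi$, the bound of~\cite{MS21} is $O(\phi^{1/3}\log^{1/2}n)$. Up to logarithmic factors, we obtain $\phi^{1/2}$ in the same time up to a factor $\gamma^{o(1)}$, and $\phi$ in time $\gamma^{2+o(1)}$. This closes the gap between the directed and undirected exponents that was pointed out in~\cite{MS21}.

We do not obtain a polylogarithmic approximation in time nearly linear in $\gamma$. That question remains open, and we return to it at the end of Section~\ref{sec:dir}.

\subsection{Related Work}

Local clustering by conductance begins with Spielman and Teng~\cite{ST13} and Andersen, Chung and Lang~\cite{ACL06}. The best previous unconditional guarantee is conductance $O(\sqrt{\phi/\eps})$ with volume $O(\gamma^{1+\eps})$~\cite{AGPT16,KL12}, and Li and Peng~\cite{LP13} proved its analogue for the bipartiteness ratio. Macgregor and Sun~\cite{MS21} state a bound of $O(\sqrt\beta)$ in time $O(\beta^{-1}\gamma\log n)$. That statement is not correct as written (Proposition~\ref{prop:counter}), and we compare with it after Theorem~\ref{thm:main}. Recent work has accelerated local PageRank~\cite{WY26,CWY26}, reaching conductance $O(\sqrt{\phi\log\gamma})$ in time $\gamma^{1+o(1)}$~\cite{LXYZ26}. These algorithms retain the square root.

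Better guarantees are known under additional expansion or connectivity assumptions~\cite{ZLM13,OZ14,KLL17,WFHMR17}, or given a seed \emph{set} that overlaps the target substantially~\cite{OZ14,FWY20}. The closest work is the flow diffusion of Fountoulakis, Wang and Yang~\cite{FWY20}; see also Liu and Gleich~\cite{LG20}. It gives conductance $O(\phi^{1/q})$ divided by the fraction of the target covered by the seeds, which in general says nothing for one seed. Our diffusion is a variant of theirs, and our main contribution is its analysis from a single vertex. The test functions in that analysis are in the spirit of Caccioppoli's inequality and of Picone's identity for the $q$-Laplacian~\cite{AH98}. Our solver adapts relaxation methods for convex-cost flows~\cite{BPT97}, and the reductions by covers are from~\cite{MS21}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Graphs are unweighted, have no loops, and are accessed through degree and neighbour queries. Isolated vertices are discarded. Arithmetic on real numbers, including powers, has unit cost. We write $\vol(S)=\sum_{u\in S}\deg(u)$, $e(A,B)$ for the number of edges from $A$ to $B$, and $\partial S$ for the set of edges leaving $S$. We put $\Phi(S)=|\partial S|/\vol(S)$, which is the conductance of $S$ when $\vol(S)\le\vol(V)/2$. Sums over $\{u,w\}$ range over edges, and sums over $w\sim u$ over neighbours. All proofs are in the appendices.

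\paragraph{Parameters.}
The algorithms receive an integer volume bound $\gamma\ge2$, a target value $\phi\ge1/\gamma$ (written $\beta$ for the bipartiteness ratio), and parameters $\theta\in[1/2,1]$ and $\eps\in(0,1]$. A target of value below $1/\gamma$ has no boundary, and breadth-first search handles that case. We write
\begin{equation}\label{eq:par}
\psi=(\phi/\eps)^\theta,\qquad \mu=(2\theta-1)^2+\eps,\qquad N=\gamma\,(\psi\gamma)^\mu,\qquad \mathcal T=\frac{N\log^2\gamma}{\eps\psi}.
\end{equation}
If $\psi>10^{-5}$, the seed alone satisfies all our theorems. Otherwise $\gamma\ge10^5$, and we replace $\theta$ by $\min\{\theta,1-1/\ln\gamma\}$. This multiplies $\psi$ by a factor in $[1,e]$, and $N$ by at most $e^2$. In the lemmas and in Proposition~\ref{prop:explore} we may therefore assume
\[
1/\gamma\le\psi\le10^{-4},\qquad q=1/\theta\in(1,2],\qquad r=q-1\ge1/\ln\gamma .
\]
Note that $\mu\le2$, $N\le\gamma^3$ and $\psi^q=\phi/\eps$. Finally, let $J(t)=\sgn(t)|t|^r$.

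\paragraph{Global subroutines.}
We use the following results on graphs with $n$ vertices and $m$ edges.
\begin{itemize}
\item[(G1)] A minimum $s$--$t$ cut in a digraph with integer capacities at most $W$ can be found deterministically in time $m^{1+o(1)}\log W$~\cite{vdB23}.
\item[(G2)] Given positive integer edge weights $c$ and vertex weights $b$, the minimum of
$\sum_{\{u,w\}}c_{uw}|z_u+z_w|\big/\sum_ub_u|z_u|$
over nonzero $z\in\{0,\pm1\}^V$ can be approximated within a factor $O(\log n)$, with probability $1-1/\mathrm{poly}(n)$. If all weights are polynomial in $b(V)$, the time is $(m+b(V))^{1+o(1)}$~\cite{SYY25}.
\item[(G3)] Let $\pi\ge0$ be polynomially bounded integer vertex weights, and let $\zeta>0$. In time $\widetilde O(m+n)$ one can find, with high probability, a partition of $V$ with $\sum_P|\partial P|=O(\zeta\pi(V)\log^2n)$ in which $e(Y,P\setminus Y)\ge\zeta\min\{\pi(Y),\pi(P\setminus Y)\}$ for every part $P$ and every $Y\subseteq P$~\cite[Theorem 3.2]{ADK25}.
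\item[(G4)] For an $n\times n$ positive semidefinite matrix of norm at most $2$, the Lanczos method finds, with probability $0.99$, a vector whose Rayleigh quotient is within $\eta$ of the maximum. It uses $O(\eta^{-1/2}\log n)$ matrix--vector products~\cite{KW92}.
\end{itemize}

\section{The Algorithm for Undirected Graphs}\label{sec:undir}

For disjoint $L,R\subseteq V_G$, the bipartiteness ratio is
\[
\beta(L,R)=1-\frac{2e(L,R)}{\vol(L\cup R)}.
\]
It was introduced by Trevisan~\cite{Tre12}, who also proved the following. For any nonzero vector $z$, a sweep over $z$ finds a pair inside its support with
\begin{equation}\label{eq:trev}
\beta(L,R)\le\sqrt{2\mathcal R(z)},\qquad\text{where}\quad \mathcal R(z)=\frac{\sum_{\{u,w\}}(z(u)+z(w))^2}{\sum_u\deg(u)z(u)^2}.
\end{equation}

\subsection{The Reduction by Double Cover}

The double cover $H$ of $G$ has twin vertices $u_1,u_2$ for each $u\in V_G$, and edges $\{u_1,w_2\}$ and $\{u_2,w_1\}$ for each edge $\{u,w\}$. Following~\cite{MS21}, we call a subset of $V_H$ \emph{simple} if it contains no two twins. The simple sets are exactly the sets $L_1\cup R_2$ with $L,R$ disjoint, and counting edges gives
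\begin{equation}\label{eq:cover}
\Phi_H(L_1\cup R_2)=\beta(L,R),\qquad \vol_H(L_1\cup R_2)=\vol_G(L\cup R).
\end{equation}

Every subset of a simple set is simple. It is therefore enough to find a small region of $H$ that \emph{contains} a low-conductance subset of the target, since a global algorithm can then be run on that region. The search for the region ignores twins and works in any graph.

\subsection{Design of the Algorithm}

We inject mass at the seed $v$ and let it spread according to a potential $x\ge1$. The flow from $u$ to a neighbour $w$ should be $J(x(u)-x(w))$, and $u$ may absorb an amount proportional to $\deg(u)x(u)^r$. For $r=1$ this is a truncated PageRank. For small $r$ the flow on an edge hardly depends on the size of the potential drop, so mass crosses a long path almost as easily as a single edge.

Algorithm~\ref{alg:explore} computes such a flow approximately. It keeps an integer level $\ell(u)$ with $x(u)=(1+\tau)^{\ell(u)}$, a flow $f(u,w)=-f(w,u)$, and the amount $s(u)$ absorbed by the sink at $u$. The \emph{residual} of the arc $(u,w)$ is $J(x(u)-x(w))-f(u,w)$, and the arc is \emph{open} if its residual is positive. The residual of the sink at $u$ is $\lambda\deg(u)x(u)^r-s(u)$, and the sink is \emph{full} if this is zero.

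\begin{algorithm}[h]
\caption{\texttt{Explore}\label{alg:explore}}
\begin{algorithmic}
\STATE \textbf{Input:} A graph $H$, a vertex $v$, and parameters $\gamma,\phi,\theta,\eps$
\STATE Set $\lambda=4\phi$, $\tau=\eps\psi/160$ and $M=2^{60}N$; implicitly set $\ell$, $f$ and $s$ to zero
\WHILE{$\sum_us(u)<\lambda M$}
\STATE Walk from $v$ along open arcs until one of the following applies to the current vertex $u$
\STATE (a) The sink at $u$ is not full: send flow along the walk into this sink, as much as the residuals and the remaining supply $\lambda M-\sum_ws(w)$ allow
\STATE (b) The walk has visited $u$ before: send the smallest residual of the cycle around that cycle
\STATE (c) The sink at $u$ is full and no open arc leaves $u$: increase $\ell(u)$ by one
\ENDWHILE
\RETURN $U=\{u:\ell(u)\ge1\}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:flow}
\texttt{Explore} can be implemented deterministically in time $O(\mathcal T)$, and $\vol(U)\le M$. On termination, every vertex $u$ satisfies
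\begin{equation}\label{eq:cons}
\sum_{w\sim u}f(u,w)\ge\lambda M\cdot\mathbf 1[u=v]-\lambda\deg(u)x(u)^r,
\end{equation}
and every edge satisfies $f(u,w)=J(x(u)-x(w)+\xi_{uw})$ for some $|\xi_{uw}|\le\tau\max\{x(u),x(w)\}$.
\end{lemma}

The complete algorithm, \texttt{LocBipartNL}, runs \texttt{Explore} on the double cover from $v_1$ with $\phi=\beta$. It then applies (G2) and a spectral sweep to the explored part of $G$, and keeps the better pair. To obtain output volume $O(\gamma)$, it uses the procedure \texttt{Extract} of Section~\ref{sec:dir} instead.

\subsection{Analysis of the Algorithm}

Fix a target $S\subseteq V_H$ with $\Phi(S)\le\phi$ and $\vol(S)\le\gamma$. The analysis of PageRank uses the symmetry of the random walk to show that, for most seeds, most of the mass stays in $S$. Our diffusion has no such symmetry, and we will not bound the mass that escapes. Instead we construct a function $h$, supported on $S$, with two properties.
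\begin{enumerate}
\item It varies slowly along the edges, so it has level sets of low conductance.
\item It is so large that one of these level sets lies in the explored region.
\end{enumerate}

The first ingredient is a smoothed indicator of $S$. It does not depend on the seed, and it determines which seeds are good.

\begin{lemma}\label{lem:barrier}
There is $g:V_H\to[0,1]$, vanishing outside $S$, such that
\begin{equation}\label{eq:sub}
\sum_{w\sim u}J(g(u)-g(w))\le\lambda\deg(u)g(u)^r\quad\text{for all }u,
\end{equation}
and the set $C=\{u:g(u)\ge1/2\}$ has volume at least $\vol(S)/2$.
\end{lemma}

We define
\[
h=x^\alpha g^8,\qquad \alpha=\frac r{1+\mu},\qquad Z=\sum_u\deg(u)h(u).
\]
We will multiply \eqref{eq:cons} by $h/x^r$ and \eqref{eq:sub} by $h/g^r$, and sum by parts. This produces two cross terms, which cancel when $r=1$. For $r<1$ they do not cancel, but their difference is dominated by the remaining terms once $\mu>(2\theta-1)^2$. The next lemma makes this precise, and it is the source of the exponent in our running time.

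\begin{lemma}\label{lem:point}
Let $c=\mu^{(1-r)/2}$ and $\kappa=1-r/8$. For all real $a,b$,
\[
Q(a,b):=J(a)(\mu a-b)+c\,J(b)(a+\kappa b)\ \ge\ \frac\eps5\max\{|a|,|b|\}^q .
\]
\end{lemma}

Integrating this inequality along each edge gives the estimates we need.

\begin{lemma}\label{lem:energy}
On termination of \texttt{Explore},
\[
\sum_{\{u,w\}}|h(u)-h(w)|\le1600\psi Z,\qquad
\sum_{\{u,w\}}\Big(\sqrt{h(u)}-\sqrt{h(w)}\Big)^2\le10^4\,\frac\phi\eps\, Z,\qquad
\frac{Mh(v)}{x(v)^r}\le66Z .
\]
\end{lemma}

The first two bounds express the first property, and the third leads to the second property.

\begin{proposition}\label{prop:explore}
For every seed $v\in C$, the set $U$ returned by \texttt{Explore} satisfies the following.
\begin{itemize}
\item[(i)] Some nonempty $X\subseteq S\cap U$ has $\Phi(X)<2200\psi$.
\item[(ii)] Some nonzero $y$ supported on $S\cap U$ has $\sum_{\{u,w\}}(y(u)-y(w))^2=O(\phi/\eps)\sum_u\deg(u)y(u)^2$.
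\end{itemize}
\end{proposition}

Together with \eqref{eq:cover} and the global subroutines, this gives our main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph, and let $L,R$ be disjoint sets with $\beta(L,R)\le\beta$ and $\vol(L\cup R)\le\gamma$, where $\beta\ge1/\gamma$. Fix $\theta\in[1/2,1]$ and $\eps\in(0,1]$, and let
\[
\psi=(\beta/\eps)^\theta,\qquad N=\gamma\,(\psi\gamma)^{(2\theta-1)^2+\eps}.
\]
There is $C\subseteq L\cup R$ with $\vol(C)\ge\vol(L\cup R)/2$ such that, from any $v\in C$ and with probability at least $2/3$, \texttt{LocBipartNL} finds
\begin{itemize}
\item[(a)] a pair with bipartiteness ratio $O\big(\min\{\sqrt{\beta/\eps},\ \psi\log\gamma\}\big)$ and volume $O(N)$;
\item[(b)] a pair with bipartiteness ratio $O(\psi\log^3\gamma)$ and volume at most $4\gamma$.
\end{itemize}
The running time is $O\big(N\log^2\gamma/(\eps\psi)\big)+N^{1+o(1)}$. The second term is not needed for (a) when $\theta=1/2$.
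\end{theorem}

Part (a) is never worse than the ratio of Li and Peng, and it is asymptotically better when $\beta/\eps$ is below a suitable inverse power of $\log\gamma$. For conductance the final step can be done exactly, so no logarithm is lost.

\begin{theorem}\label{thm:cond}
Let $S$ be a set in an undirected graph with $\Phi(S)\le\phi$ and $\vol(S)\le\gamma$, and let $\psi,N,\mathcal T$ be as in \eqref{eq:par}. There is $C\subseteq S$ with $\vol(C)\ge\vol(S)/2$ such that, from any $v\in C$, a deterministic algorithm finds a set $S'$ with $\Phi(S')=O((\phi/\eps)^\theta)$ and $\vol(S')=O(N)$ in time $O(\mathcal T)+N^{1+o(1)}$.
\end{theorem}

As in~\cite{AGPT16,KL12}, Theorem~\ref{thm:cond} bounds the conductance when the output volume is at most half that of the graph. Theorem~\ref{thm:main} needs no such proviso.

Theorem 1 of~\cite{MS21} asserts ratio $O(\sqrt\beta)$, volume $O(\gamma/\beta)$ and time $O(\beta^{-1}\gamma\log n)$ for the algorithm \texttt{LocBipartDC}. The proof of their Lemma 6 removes a logarithm by scaling down the edge weights, but the base case of the underlying induction needs integer volumes. The following proposition shows that the stated guarantee fails.

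\begin{proposition}\label{prop:counter}
For every sufficiently small constant $\beta>0$ there are arbitrarily large instances that satisfy the hypotheses of \cite[Theorem 1]{MS21}, and on which \texttt{LocBipartDC} returns no pair from any seed.
\end{proposition}

With $\theta=1/2$ and $\eps=1/\log_2\gamma$, Theorem~\ref{thm:main}(a) gives ratio $O(\sqrt{\beta\log\gamma})$ and volume $O(\gamma)$ in time $\widetilde O(\gamma/\sqrt\beta)$. When $\beta\le\gamma^{-\delta}$ for a constant $\delta\in(0,1]$, we improve even on the asserted bounds, in all three quantities at once. Indeed, for $\theta=1/2+\sqrt\delta/6$ and $\eps=\delta/9$, part (b) gives ratio $O(\beta^{1/2+\sqrt\delta/6}\log^3\gamma)$ and volume $4\gamma$ in time $\gamma\beta^{-8/9-o(1)}$.

\section{The Algorithm for Digraphs}\label{sec:dir}

For disjoint sets $L,R$ in a digraph, write $\vol(L,R)=\vol_{\rm out}(L)+\vol_{\rm in}(R)$ for the sum of the out-degrees in $L$ and the in-degrees in $R$. The flow ratio of~\cite{MS21} is
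\[
F(L,R)=1-\frac{2e(L,R)}{\vol(L,R)}.
\]

\subsection{The Reduction by Semi-Double Cover}

The semi-double cover $H$ has twins $u_1,u_2$ for each vertex $u$, and one undirected edge $\{u_1,w_2\}$ for each arc $(u,w)$. As shown in~\cite{MS21},
\begin{equation}\label{eq:semi}
\Phi_H(L_1\cup R_2)=F(L,R),\qquad \vol_H(L_1\cup R_2)=\vol(L,R).
\end{equation}
Exchanging twins is no longer a symmetry of $H$. This does not affect Proposition~\ref{prop:explore}, which holds in any graph. It remains to find a simple set of low conductance inside $U$.

\subsection{Design and Analysis of the Algorithm}

The set $X$ promised by Proposition~\ref{prop:explore} may be a tiny part of $U$, so a single expander decomposition of $U$ could cut it to pieces. We therefore decompose repeatedly, with respect to a shrinking set $A$ of active vertices. Given weights $\pi$, a parameter $\zeta$ and a set $P\subseteq U$, define for $Y\subseteq P$
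\[
b_P(Y)=e(Y,P\setminus Y)+e(Y,V_H\setminus U),\qquad
\cost_P(Y)=b_P(Y)+\zeta\pi(P\setminus Y)+\frac{\zeta\pi(P)}{8\gamma}\vol(Y).
\]

\begin{algorithm}[h]
\caption{\texttt{Extract}}
\begin{algorithmic}
\STATE \textbf{Input:} A set $U\subseteq V_H$ with $\vol(U)\le M$, a volume bound $\gamma$, and a conductance bound $\eta$
\STATE Set $k=\lfloor\log_2M\rfloor+1$ and $A=U$; let $\zeta$ be the least power of two with $\zeta\ge32k\eta$
\WHILE{$A\neq\emptyset$}
\STATE Set $\pi(Y)=\vol(Y\cap A)$, and partition $H[U]$ by (G3) with parameter $\zeta$
\STATE For each part $P$ with $\pi(P)>0$, find a simple $Y_P\subseteq P$ minimising $\cost_P$ within a factor $2$
\STATE Call such a part \emph{good} if $\cost_P(Y_P)\le\zeta\pi(P)/2$
\IF{the good parts have total weight at least $\pi(U)/2$}
\RETURN the set $Y_P$ of least conductance among the good parts
\ENDIF
\STATE Remove from $A$ all vertices outside the good parts
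\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:extract}
Let $\gamma\le M$ and $1/\gamma\le\eta\le1$. Suppose that $U$ contains a nonempty simple set $X$ with $\Phi(X)\le\eta$ and $\vol(X)\le\gamma$. Then \texttt{Extract} runs in time $M^{1+o(1)}$ and, with high probability, returns a simple set $Y$ with $\Phi(Y)=O(\eta\log^3M)$ and $\vol(Y)\le4\gamma$.
\end{lemma}

Our algorithm for digraphs runs \texttt{Explore} from $v_1$ if $v\in L$ and from $v_2$ if $v\in R$, and then runs \texttt{Extract} with $\eta=2200\psi$. If the side of $v$ is unknown, both can be tried.

\begin{theorem}\label{thm:dir}
Let $G$ be a digraph, let $L,R$ be disjoint sets with $F(L,R)\le\phi$ and $\vol(L,R)\le\gamma$, and let $\psi,N,\mathcal T$ be as in \eqref{eq:par}. There is $C\subseteq L\cup R$ with $\vol(C\cap L,C\cap R)\ge\vol(L,R)/2$ such that, from any $v\in C$ and with probability at least $2/3$, the algorithm returns disjoint sets $L',R'$ with
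\[
F(L',R')=O\big((\phi/\eps)^\theta\log^3\gamma\big)\qquad\text{and}\qquad\vol(L',R')\le4\gamma .
\]
The running time is $O(\mathcal T)+N^{1+o(1)}$.
\end{theorem}

\paragraph{Further Discussion.}
One would like ratio $\beta\,\mathrm{polylog}\,\gamma$ in time $\gamma^{1+o(1)}\mathrm{poly}(1/\beta)$. We have neither proved nor disproved that this is possible, and we do not claim that our trade-off is optimal. Tuning Lemma~\ref{lem:point} will not be enough. In the limit $r\to0$, the inequality $Q\ge0$ forces $c\ge1$ (take $0<a\ll b$) and $\mu\ge c$ (take $0<b\ll-a$), so this argument cannot beat the exponent $2$ at $\theta=1$. Finally, we have made no attempt to optimise the constants, and we report no experiments.

\appendix

\section{Omitted detail from Section~\ref{sec:undir}}

\paragraph{Analysis of \texttt{Explore}.}
We first verify that the algorithm computes the intended flow, and that it does so locally.

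\begin{proof}[Proof of Lemma~\ref{lem:flow}]
The algorithm maintains three invariants.
\begin{itemize}
\item[(I1)] $\sum_{w\sim u}f(u,w)+s(u)$ equals $\sum_ws(w)$ if $u=v$, and $0$ otherwise.
\item[(I2)] $f(u,w)\ge J\big(x(u)/(1+\tau)-x(w)\big)$ for every arc $(u,w)$.
\item[(I3)] $s(u)\le\lambda\deg(u)x(u)^r$, and $s(u)\ge\lambda\deg(u)(1+\tau)^{r(\ell(u)-1)}$ if $\ell(u)\ge1$.
\end{itemize}
Invariant (I1) is conservation of flow. Invariant (I3) holds because a vertex rises only when its sink is full. Invariant (I2) holds initially. Sending flow along $(u,w)$ increases $f(u,w)$ and leaves $f(w,u)\ge J(x(w)-x(u))$, so it preserves (I2) in both directions. Just before $u$ rises, every arc leaving $u$ has $f(u,w)\ge J(x(u)-x(w))$, which is (I2) for the new level. For arcs entering $u$, the right-hand side of (I2) only decreases.

On termination, (I1) and (I3) give \eqref{eq:cons}. Applying (I2) in both directions gives $-\tau x(u)\le\xi_{uw}\le\tau x(w)$. Since $\sum_us(u)\le\lambda M$, invariant (I3) gives $\vol(U)\le M$. Moreover $(1+\tau)^{r(\ell-1)}\ge r\tau\ell/2$ for $\ell\ge1$, so at all times
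\[
B:=\sum_u\deg(u)\ell(u)\le\frac{2M}{r\tau}.
\]

Every iteration except the last reduces the residual of an edge to zero, fills a sink, or raises a level. Edge residuals are initially zero, and a zero residual stays zero until an endpoint rises. So the edge $\{u,w\}$ is reduced to zero at most $\ell(u)+\ell(w)$ times, which is at most $B$ in total. The walks visit only $v$, $U$ and the neighbours of $U$, which are at most $2B+1$ vertices. The sink at $u$ is filled at most $\ell(u)+1$ times. Hence there are $O(B+1)$ iterations.

To avoid retracing walks, we keep a forest of open arcs directed towards the roots, in which every non-root vertex has a full sink. We store it in dynamic trees~\cite{ST83}, which support finding a root, linking, cutting, and minimising or shifting the residuals on a path to the root, in logarithmic amortised time. Each visited vertex also keeps a list of its open outgoing arcs.

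Let $u$ be the root of the tree containing $v$. If its sink is not full, we perform (a) on the tree path. Otherwise, suppose that $u$ has an open arc $(u,w)$. We link along it if $w$ lies in another tree. If $w$ lies in the same tree, we perform (b) on the cycle formed by this arc and the tree path from $w$ to $u$. If $u$ has no open arc, we cut the tree arcs entering $u$, perform (c), and update the lists for the $\deg(u)$ edges at $u$. Tree arcs whose residual reaches zero are cut. There are at most $2B$ cuts, and hence $O(B+1)$ links. The total time is $O(M\log M/(r\tau))=O(\mathcal T)$.
\end{proof}

\paragraph{The smoothed indicator.}
We obtain $g$ from a variational problem.

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
Among functions $V_H\to[0,1]$ that vanish outside $S$, let $g$ minimise
\[
\sum_{\{u,w\}}|g(u)-g(w)|^q-\lambda\sum_u\deg(u)g(u)^q .
\]
A minimiser exists by compactness, and the objective is differentiable since $q>1$. If $g(u)>0$, then $g(u)$ can be decreased, so the partial derivative at $u$ is at most zero. This is \eqref{eq:sub}. If $g(u)=0$, the left-hand side of \eqref{eq:sub} is at most zero.

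Comparing $g$ with the indicator of $S$ gives
\[
\lambda\sum_{u\in S}\deg(u)(1-g(u)^q)\le|\partial S|\le\phi\,\vol(S).
\]
Every $u\in S\setminus C$ has $1-g(u)^q\ge1/2$. Therefore $\vol(S\setminus C)\le2\phi\,\vol(S)/\lambda=\vol(S)/2$.
\end{proof}

\paragraph{The approximate symmetry.}
We next prove the pointwise inequality and integrate it.

\begin{proof}[Proof of Lemma~\ref{lem:point}]
Let $\nu=2\theta-1=(1-r)/(1+r)$ and $\omega=\max_{0\le t\le1}(t^r-t)$. We claim that $\omega\le\kappa\nu$. Both sides vanish for $r=1$. For $r<1$ the maximum is attained at $t=r^{1/(1-r)}$, so $\omega/\nu=(1+r)r^{r/(1-r)}$. On $(0,1]$ we have
\[
\ln(1+r)\le r-\frac{r^2}4\qquad\text{and}\qquad\ln\frac1r\ge\frac{2(1-r)}{1+r}\ge\frac{(1-r)(3-r)}2 .
\]
Hence $\ln(\omega/\nu)\le r-r^2/4-r(3-r)/2\le-r/4$. The claim follows because $e^{-r/4}\le1-r/8$.

Put $\rho=\sqrt\mu$ and $b=\rho z$. Then $cJ(b)=\rho J(z)$, and
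\[
Q(a,b)=\rho^2|a|^q+\kappa\rho^2|z|^q-\rho\big(J(a)z-J(z)a\big).
\]
Let $A=\max\{|a|,|z|\}$ and write $\min\{|a|,|z|\}=tA$. Then $|J(a)z-J(z)a|=(t^r-t)A^q\le\kappa\nu A^q$. Since $\rho^2-\nu^2=\eps$, we obtain
\[
Q(a,b)\ge\kappa\rho(\rho-\nu)A^q=\frac{\kappa\rho\,\eps}{\rho+\nu}A^q\ge\frac{7\eps}{16}A^q .
\]
Finally $\rho\le\sqrt2$, so $\max\{|a|,|b|\}^q\le2A^q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Identify each edge $\{u,w\}$ with $[0,1]$, with $w$ at $0$ and $u$ at $1$, and extend $x$ and $g$ linearly along it. This extends $h$ and the two test functions
\[
t_1=h/x^r=x^{-\mu\alpha}g^8,\qquad t_2=x^\alpha g^{8-r}.
\]
Primes denote derivatives along the edge. Edges on which $g$ vanishes identically contribute nothing below, and we omit them. In the interior of any other edge, define
\[
a_0=\frac{\alpha x'}x,\qquad a=\frac{\alpha(x'+\xi_{uw})}x,\qquad b=\frac{8g'}g,\qquad m=\max\{|a|,|b|\}.
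\]

\emph{Step 1: one edge.}
By Lemma~\ref{lem:flow}, $|\xi_{uw}|\le\tau(x+|x'|)$ at every point of the edge. As $\alpha\le1$, this gives $|a-a_0|\le\tau(1+|a_0|)$, and therefore
\begin{equation}\label{eq:err}
|a-a_0|\le2\tau(1+m),\qquad |h'|=h|a_0+b|\le h(3m+\psi).
\end{equation}
We have $\alpha^rf(u,w)=x^rJ(a)$ and $8^rJ(g')=g^rJ(b)$. Also $t_1'=t_1(b-\mu a_0)$ and $t_2'=t_2(a_0+\kappa b)$. Hence
\[
-\alpha^rf(u,w)\,t_1'+8^rc\,J(g')\,t_2'=h\Big(Q(a,b)-(a-a_0)\big(\mu J(a)+cJ(b)\big)\Big).
\]
Since $\mu+c\le4$, the subtracted term is at most
\[
8\tau(m^r+m^q)=\frac\eps{20}(\psi m^r+\psi m^q)\le\frac\eps{20}(\psi^q+2m^q).
\]
Using Lemma~\ref{lem:point} and $\eps\psi^q=\phi$, we conclude that
\begin{equation}\label{eq:edge}
-\alpha^rf(u,w)\,t_1'+8^rc\,J(g')\,t_2'\ \ge\ h\Big(\frac\eps{10}m^q-\frac\phi{20}\Big).
\end{equation}

\emph{Step 2: summation by parts.}
Define the following sums of integrals over the edges:
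\[
I=\sum\int h,\qquad K=\sum\int hm^q,\qquad T=\sum\int|h'|.
\]
They are finite, because $h$ contains the factor $g^8$. The quantities $f(u,w)$ and $J(g')$ are constant along each edge. So \eqref{eq:cons} and \eqref{eq:sub} give
\begin{align*}
\sum\int f(u,w)\,t_1'&=\sum_ut_1(u)\sum_{w\sim u}f(u,w)\ \ge\ \lambda Mt_1(v)-\lambda Z,\\
\sum\int J(g')\,t_2'&=\sum_ut_2(u)\sum_{w\sim u}J(g(u)-g(w))\ \le\ \lambda Z .
\end{align*}
Note that $\alpha^r+8^rc\le1+8\sqrt2\le13$ and $\alpha^r\ge r^r/3\ge1/5$. Integrating \eqref{eq:edge} and summing over the edges therefore yields
\begin{equation}\label{eq:master}
\frac\eps{10}K+\frac\lambda5Mt_1(v)\le13\lambda Z+\frac\phi{20}I .
\end{equation}

\emph{Step 3: the three bounds.}
As $\lambda=4\phi$, inequality \eqref{eq:master} gives $K\le\psi^q(520Z+I/2)$. By \eqref{eq:err} and $m\le\psi+\psi^{-r}m^q$,
\[
T\le4\psi I+3\psi^{-r}K\le\psi(1560Z+5.5I).
\]
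On each edge $h\le\frac12\big(h(u)+h(w)+\int|h'|\big)$, so $I\le(Z+T)/2$. Since $\psi\le10^{-4}$, these two inequalities imply $I\le Z$. Thus $T\le1600\psi Z$, which gives the first bound. Substituting $I\le Z$ in \eqref{eq:master} gives $Mt_1(v)\le66Z$, which is the third bound.

For the second bound we use the subadditivity of $t\mapsto t^{q/2}$, then Jensen's inequality, and then \eqref{eq:err}:
\[
\Big(\sqrt{h(u)}-\sqrt{h(w)}\Big)^2\le\big|h(u)^{1/q}-h(w)^{1/q}\big|^q\le\int\big|(h^{1/q})'\big|^q\le\int h(3m+\psi)^q .
\]
The sum over all edges is at most $18K+2\psi^qI\le10^4\psi^qZ$.
\end{proof}

\paragraph{Analysis of \texttt{LocBipartNL}.}
We now locate a good level set of $h$ and prove the theorems.

\begin{proof}[Proof of Proposition~\ref{prop:explore}]
For $t\ge1$ let $X_t=\{u:h(u)>t\}$. A vertex with $h(u)>1$ has $g(u)>0$ and $x(u)>1$, so $X_t\subseteq S\cap U$. If some nonempty $X_t$ has no boundary, this set and its indicator satisfy (i) and (ii). Assume that there is no such set. By Lemma~\ref{lem:energy},
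\begin{equation}\label{eq:coarea}
h(v)-1\le\int_1^\infty|\partial X_t|\,dt\le1600\psi Z .
\end{equation}

We claim that $Z\ge4\gamma$. Otherwise \eqref{eq:coarea} and $\psi\gamma\ge1$ give $h(v)\le2^{13}\psi\gamma$. As $g(v)\ge1/2$ and $\mu\le2$,
\[
\frac{h(v)}{x(v)^r}=h(v)^{-\mu}g(v)^{8(1+\mu)}\ge2^{-50}(\psi\gamma)^{-\mu}.
\]
The third bound of Lemma~\ref{lem:energy} then gives $M\le264\cdot2^{50}N<2^{60}N$, a contradiction.

Since $h$ is supported on $S$, we have $\int_1^\infty\vol(X_t)\,dt\ge Z-\gamma\ge3Z/4$. Comparing with \eqref{eq:coarea}, some nonempty $X_t$ has $\Phi(X_t)\le6400\psi/3$, which proves (i).

For (ii), take $y=\max\{\sqrt h-1,0\}$, which is supported on $S\cap U$. We have $y^2\ge h/2-1$ pointwise, so $\sum_u\deg(u)y(u)^2\ge Z/2-\gamma\ge Z/4$. The second bound of Lemma~\ref{lem:energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
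Apply Lemma~\ref{lem:barrier} to $S=L_1\cup R_2$ with $\phi=\beta$, and let $C$ be the projection to $G$ of the resulting set. Exchanging twins is an automorphism of $H$. So for $v\in C$, Proposition~\ref{prop:explore} applies to the seed $v_1$ and one of the simple targets $L_1\cup R_2$ and $R_1\cup L_2$. The set $X$ it provides is simple and has volume at most $\gamma$. Part (b) follows from Lemma~\ref{lem:extract} with $\eta=2200\psi$, together with \eqref{eq:cover}.

For (a), let $U'$ be the projection of $U$ to $G$. Then $\vol(U')\le M$, and $U'$ contains a pair of ratio $O(\psi)$. Form a weighted graph from $G[U']$ by adding a triangle and redirecting all edges that leave $U'$ to one vertex of the triangle. Let $b$ equal $\deg_G$ on $U'$ and $1$ on the triangle, and give each triangle edge weight $\vol(U')+3$.

A vector in $\{0,\pm1\}$ that is nonzero on the triangle has objective at least $2$ in (G2). For any other vector, the objective is the bipartiteness ratio in $G$ of the pair it defines. We run (G2) a constant number of times. Either we obtain a pair in $U'$ of ratio $O(\psi\log\gamma)$, or this bound exceeds $1$ and the pair $(\{v\},\emptyset)$ satisfies it. This takes time $N^{1+o(1)}$.

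Next, take $y$ from Proposition~\ref{prop:explore}(ii) and set $z(u)=y(u_1)-y(u_2)$. The support of $y$ is simple, so $z$ and $y$ have the same degree-weighted norm. For each edge $\{u,w\}$ of $G$,
\[
(z(u)+z(w))^2\le2(y(u_1)-y(w_2))^2+2(y(w_1)-y(u_2))^2 .
\]
Hence $z$ is supported on $U'$ and $\mathcal R(z)=O(\beta/\eps)$. For vectors supported on $U'$, the quantity $2-\mathcal R$ is, after scaling by square roots of degrees, the Rayleigh quotient of the principal submatrix on $U'$ of the normalised Laplacian of $G$. So (G4) with $\eta=\beta/\eps$ finds such a vector with $\mathcal R=O(\beta/\eps)$, and \eqref{eq:trev} gives a pair in $U'$ of ratio $O(\sqrt{\beta/\eps})$. This takes time $O(N\log\gamma/\sqrt{\beta/\eps})=O(\mathcal T)$. When $\theta=1/2$, this step alone proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Run \texttt{Explore} on the graph itself, and let $\eta$ be the least power of two with $\eta\ge2200\psi$. By Proposition~\ref{prop:explore}(i), the minimum of $|\partial Y|-\eta\,\vol(Y)$ over $Y\subseteq U$ is negative. As in~\cite{LR04}, a minimiser $S'$ is found by one minimum cut in a graph of size $O(M)$, to which we apply (G1). It is nonempty and satisfies $\Phi(S')<\eta$ and $\vol(S')\le M$.
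\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
There are constants $d$ and $c_0>0$, and arbitrarily large $d$-regular bipartite graphs on $n$ vertices, in which every set of at most $n/2$ vertices has conductance at least $c_0$. Let $L,R$ be the two sides, let $\gamma=dn$, and fix $\beta<c_0^2/7560$. Then $\beta(L,R)=0\le\beta$.

With the parameters of \cite[Theorem 1]{MS21}, \texttt{LocBipartDC} computes an approximate PageRank vector with teleport probability $20\beta$ and push threshold $1/(20\gamma)$. Every vertex in its support has been pushed, and so has PageRank at least $\beta/n$. The total PageRank at distance more than $t$ from the seed is at most $(1-20\beta)^t$. The support therefore has at most $d^{t+1}+n(1-20\beta)^t/\beta$ vertices, which is $o(n)$ for $t=\lfloor\frac12\log_dn\rfloor$.

For large $n$, every pair examined by the sweep thus has $\beta(L',R')\ge\Phi(L'\cup R')\ge c_0$. The algorithm accepts only pairs of ratio at most $\sqrt{7560\beta}<c_0$.
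\end{proof}

\section{Omitted detail from Section~\ref{sec:dir}}

\paragraph{Analysis of \texttt{Extract}.}
We first explain how the sets $Y_P$ are found, and then show that the algorithm cannot exhaust the active set.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
To find $Y_P$ we use the doubling technique of~\cite{HMNT93}. Write $\bar u$ for the twin of $u$. We minimise $\cost_P(Y)+\cost_P(Y')$ over $Y,Y'\subseteq P$, subject to the implications $u\in Y\Rightarrow\bar u\notin Y'$. In the variables $\mathbf 1[u\in Y]$ and $\mathbf 1[u\notin Y']$, the objective is a cut function plus linear terms, and each implication is an arc of infinite capacity. So this is a minimum cut problem of size $O(\vol(P))$, with capacities polynomial in $M$ after scaling.

Let $Y_P=Y\cap Y'$, which is simple by the implications. The function $\cost_P$ is nonnegative and submodular, so $\cost_P(Y_P)\le\cost_P(Y)+\cost_P(Y')$. Any simple set $Y^*$ gives a feasible solution $(Y^*,Y^*)$. Hence $Y_P$ is within a factor $2$ of the best simple set.

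A round that does not return reduces $\vol(A)$ by more than half, so there are at most $k$ rounds. By (G1) and (G3), each takes time $M^{1+o(1)}$. We pad $H[U]$ with isolated vertices of weight zero when calling (G3), so that all calls succeed with high probability in $M$. Assume that they do.

Suppose that the algorithm returns. The definition of a good part gives
\[
\vol(Y_P)\le4\gamma,\qquad \pi(Y_P)\ge\pi(P)/2,\qquad b_P(Y_P)\le\zeta\pi(P)/2 .
\]
Summing over the good parts, we get $\sum_P\vol(Y_P)\ge\pi(U)/4$ and
\[
\sum_P|\partial Y_P|\le\sum_P\big(b_P(Y_P)+e(P,U\setminus P)\big)=O(\zeta\pi(U)\log^2M).
\]
So the returned set has conductance $O(\zeta\log^2M)=O(\eta\log^3M)$.

It remains to show that the algorithm returns. Consider a part $P$ with $\pi(P)>0$ that is not good, and let $X_P=X\cap P$. This set is simple, so $\cost_P(X_P)>\zeta\pi(P)/4$. Since $\vol(X_P)\le\gamma$,
\[
b_P(X_P)+\zeta\pi(P\setminus X_P)>\zeta\pi(P)/8 .
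\]
If $\pi(P\setminus X_P)\le\pi(P)/16$, this gives $b_P(X_P)\ge\zeta\pi(P)/16$. Otherwise (G3) gives $b_P(X_P)\ge\zeta\min\{\pi(X_P),\pi(P)/16\}$. In both cases $b_P(X_P)\ge\zeta\pi(X_P)/16$.

Within one round, the terms $b_P(X_P)$ count disjoint subsets of $\partial X$. The vertices of $X$ removed from $A$ in that round therefore have volume at most $16|\partial X|/\zeta$. Over all rounds this is at most $16k\eta\,\vol(X)/\zeta\le\vol(X)/2$. So $A$ never becomes empty, and the algorithm returns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
By \eqref{eq:semi}, the simple set $S=L_1\cup R_2$ has $\Phi(S)\le\phi$ and $\vol(S)\le\gamma$. Let $C$ be the projection to $G$ of the set given by Lemma~\ref{lem:barrier}. For $v\in C$, Proposition~\ref{prop:explore} shows that $U$ contains a nonempty set $X\subseteq S$ with $\Phi(X)\le2200\psi$. This set is simple and has volume at most $\gamma$.

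By Lemma~\ref{lem:extract}, \texttt{Extract} returns a simple set $L'_1\cup R'_2$ of conductance $O(\psi\log^3\gamma)$ and volume at most $4\gamma$. By \eqref{eq:semi}, the pair $(L',R')$ has the required properties. Lemmas~\ref{lem:flow} and~\ref{lem:extract} give the running time.
\end{proof}

\end{document}
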